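\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\pot}{\mathcal{W}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
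\newtheorem{remark}[theorem]{Remark}

\title{Slant sums and Laurent polynomial mirrors\\ of quiver moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every Fano quiver flag variety has a Laurent polynomial mirror. The same holds for the anticanonical moduli space of any acyclic quiver and indivisible dimension vector, provided that semistability and stability agree. This includes the Kronecker moduli spaces with coprime dimensions. The mirror has positive algebraic coefficients, and its Newton polytope is polar to an explicit polytope of nonnegative matrices.

The proof takes the slant sum of the quiver with two complete flag quivers at every gauge vertex. The enlarged theory has an elementary mirror potential, and its partition function satisfies a branching rule. When the flag varieties shrink, the branching rule becomes a factorization, one factor of which is the quantum period.
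\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Mirrors of Fano varieties}

The \emph{quantum period} of a smooth Fano variety $X$ is the series
\[
G_X(t)=1+\sum_{k\geq 2}\big\langle [\mathrm{pt}]\,\psi^{k-2}\big\rangle_{0,1,k}\,t^k ,
\]
where the bracket is the sum of the genus zero descendant invariants over curve classes of anticanonical degree $k$. A Laurent polynomial $f$ in $\dim X$ variables is a \emph{mirror} of $X$ if
\[
G_X(t)=\sum_{k\geq0}\CT(f^k)\,\frac{t^k}{k!},
\]
where $\CT$ is the constant term. Mirrors are conjectured to exist in great generality \cite{Prz,CCGGK}, and they are the basis of a program to classify Fano varieties.

For toric varieties the conjecture is a theorem of Givental \cite{GivToric}. For flag varieties, mirrors were proposed in \cite{GivFlag,EHX,BCKS}, and mirror theorems were proved in \cite{GivFlag,MR,LT,Chow}. The \emph{quiver flag varieties} of Craw \cite{Craw} generalize type $A$ flag varieties, and they serve as ambient spaces in the search for Fano fourfolds \cite{Kal1}. Kalashnikov \cite{Kal2} used toric degenerations to produce conjectural mirrors when the quiver is $Y$-shaped. Heuberger and Kalashnikov \cite{HK} extended this approach to examples of Kronecker moduli spaces. These candidates were tested on finitely many coefficients of $G_X$. As far as we know, for a general quiver flag variety no Laurent polynomial had been proposed.

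\subsection{Mirrors of quiver moduli}

Let $Q$ be a quiver without oriented cycles and let $r\in\Z_{>0}^{Q_0}$. Put
\[
\mathbf N=\bigoplus_{i\to j}\Hom(\C^{r_i},\C^{r_j}),\qquad G=\Big(\prod_{i}GL_{r_i}\Big)\big/\C^\times,
\]
and let $\theta=\det\mathbf N$ be the anticanonical character of $G$.

\begin{assumption}\label{ass}
The vector $r$ is indivisible, every $\theta$-semistable point of $\mathbf N$ is $\theta$-stable, and $X=\mathbf N/\!\!/_\theta G$ is nonempty of dimension $n\geq1$.
\end{assumption}

Then $X$ is smooth and projective \cite{King}, and it is Fano because $\theta$ descends to $-K_X$. These are the varieties studied in \cite{FRS}.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:intro}
Under Assumption \ref{ass}, the variety $X$ has a mirror $f$. The coefficients of $f$ are positive real algebraic numbers, and its Newton polytope is $n$-dimensional and contains the origin in its interior.
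\end{theorem}

\begin{corollary}[Corollary \ref{cor:flag}]
Every Fano quiver flag variety has a mirror.
\end{corollary}

The exponents of $f$ are found by linear programming from the inequalities \eqref{eq:forms} below, and its coefficients by minimizing one convex function. We do not prove that the coefficients can always be taken to be integers, and we do not treat zero loci in $X$.

\subsection{Slant sums with flag quivers}

Dinkins, Krylov, and Lance \cite{DKL} introduced the \emph{slant sum} of two quiver gauge theories, in which a gauge vertex of the first is glued to a framing vertex of the second. They showed that the vertex function of a slant sum branches: it is a sum over fixed quasimaps to the first variety, and each summand contains the vertex function of the second with its framing parameters shifted by the degrees. If the second function does not depend on those parameters, then the sum factorizes. We use this idea, but none of the theorems of \cite{DKL}, whose subject is Nakajima varieties.

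At each vertex $i$ of $Q$, we attach two copies of the quiver with gauge ranks $1,2,\dots,r_i-1$ and framing rank $r_i$. The partition function of this complete flag quiver is a Whittaker function. Let $\psi_a(y)$ be the product of these functions over $i$, where $a$ denotes the framing parameters and $y$ the K\"ahler parameters. In the slant sum, $a$ becomes an integration variable. Our first step is to write the resulting integral as the integral of the exponential of an explicit potential $\pot$, with one variable $w_\rho$ for each weight $\rho$ of $\mathbf N$.

\begin{theorem}[Theorem \ref{thm:slant}]
There is a nonzero constant $\kappa$ such that
\[
\int_{\sum w_\rho\rho=z-y}e^{-\pot(w;y)}\,dw=\kappa\int\frac{\prod_\rho\Gamma(\rho(a))}{\prod_{\alpha}\Gamma(\alpha(a))}\,\psi_{-a}(y)\,\psi_a(z)\,da ,
\]
where $\alpha$ runs over the roots of $G$.
\end{theorem}

The residues of the right-hand side give a branching rule, Theorem \ref{thm:branch}. It involves the $I$-function of $X$, with each term weighted by the Whittaker functions at shifted framing parameters. We then let $y$ go to infinity in the antidominant chamber, which shrinks the flag varieties. The normalized Whittaker functions lose their dependence on $a$, and the $I$-function of $X$ factors out. On the left-hand side, $\dim \prod_i \mathrm{Fl}(\C^{r_i})^2$ of the variables freeze at a critical point. The terms of $\pot$ that survive in the other variables form $f$.

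\subsection{Connection with geometric crystals}

The potential $\pot$ is built from the geometric crystals of Berenstein and Kazhdan \cite{BK}. The commuting row and column crystals on matrices appear in \cite{DK} and, in geometric form, in \cite{BFPS}. Whittaker functions are characters of geometric crystals \cite{Lam,Chh}, and related potentials for tensor product multiplicities appear in \cite{GS}. For a single arrow from a vertex of rank one, Proposition \ref{prop:eigen} is the Baxter operator identity of \cite{GLO}. The role of the Toda lattice in nonabelian mirror symmetry is explained in \cite{Tel}, and the comparison of real exponential integrals with the Gamma class follows \cite{GI}. We prove directly everything that we need about crystals.

\subsection{Outline}

Section \ref{sec:quiver} fixes notation and recalls the $I$-function of $X$. In Section \ref{sec:pot} we define $\pot$ and compute its integral. Section \ref{sec:branch} contains the branching rule. In Section \ref{sec:mirror} we construct $f$ and prove Theorem \ref{thm:intro}. Section \ref{sec:cons} treats quiver flag varieties and works out an example.

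\section{Quiver moduli and their quantum periods}\label{sec:quiver}

\subsection{Weights and stability}

Assumption \ref{ass} is in force until Section \ref{sec:cons}. Let $T\subset G$ be the diagonal torus, of rank $\ell$, and let $\ft$ be the real span of its cocharacters. We identify $\ft$ and $\ft^*$ with the vectors in $\bigoplus_i\R^{r_i}$ whose coordinates sum to zero, using the standard inner product. Let $\fz\subset\ft^*$ be the subspace fixed by the Weyl group. It is spanned by the characters of $G$.

The letter $\rho$ runs over the $N=\dim\mathbf N$ weights of $\mathbf N$, with multiplicity, so $\theta=\sum\rho$. Since $Q$ is acyclic, we can fix $a_0\in\fz$ with $\rho(a_0)>0$ for all $\rho$. Define
\[
\wt:\R^N\to\ft^*,\qquad \wt(w)=\sum_\rho w_\rho\,\rho .
\]
This map is surjective, and $\wt(\one)=\theta$ for $\one=(1,\dots,1)$. Lebesgue measures are normalized by the evident lattices.

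By King's criterion, there is an open cone $\fc\subset\fz$ containing $\theta$ whose elements all have the same semistable locus as $\theta$. We call a character $\chi\in\fc$ \emph{generic} if $\chi(r')\neq0$ for every dimension vector $0<r'<r$. Since $r$ is indivisible, the rays through generic characters are dense in $\fc$.

Fix a generic $\chi$. The quotient $X_T=\mathbf N/\!\!/_\chi T$ is a moduli space of thin representations of a quiver, and it is a smooth projective toric variety. A power series $\varphi(x)$ on $\ft$ defines a cohomology class on $X_T$, and also a class on $X$ if it is Weyl invariant. In that case Martin's formula \cite{Mar} says that
\begin{equation}\label{eq:martin}
\int_{X_T}\varphi(x)\prod_{\alpha}\alpha(x)=\prod_i r_i!\,\int_X\varphi(x),
\end{equation}
where the product on the left is over all roots.

\subsection{The $I$-function}

A cocharacter $d$ of $T$ is \emph{effective} if $\chi$ lies in the cone spanned by $\{\rho:\rho(d)\geq0\}$. By genericity, $\chi$ then lies in the interior of this cone. Hence there is $c_0>0$ such that
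\begin{equation}\label{eq:eff}
\chi(d)\geq c_0|d|\qquad\text{for all effective $d$.}
\end{equation}
For a linear functional $\beta$ on $\fz$ and a Weyl invariant entire function $h$ on $\ft_\C$, put
\[
I^h_\beta(x)=\sum_{\substack{d\text{ effective}\\ d|_\fz=\beta}}h(x+d)\prod_{\alpha>0}(-1)^{\alpha(d)}\frac{\alpha(x+d)}{\alpha(x)}\prod_\rho\frac{\Gamma(1+\rho(x))}{\Gamma(1+\rho(x+d))}.
\]
The sum is finite, and it is antisymmetric after multiplication by $\prod_{\alpha>0}\alpha(x)$. So $I^h_\beta$ is Weyl invariant and holomorphic near $0$. Its Taylor coefficients depend continuously on $h$ for locally uniform convergence. We write $g_\beta=I_\beta^{1}(0)$ for the value at $h=1$, $x=0$.

\begin{theorem}[\cite{Webb,CK,Zhou}]\label{thm:I}
Let $g_k=\sum_{\theta(\beta)=k}g_\beta$. Then $G_X(t)=e^{-g_1t}\sum_{k\geq0}g_kt^k$.
\end{theorem}

This combines two results. By Webb's abelianization theorem \cite{Webb}, $I^1_\beta$ is the degree $\beta$ coefficient of the quasimap $I$-function of $X$, with the loop parameter set to $1$. By quasimap wall-crossing \cite{CK,Zhou}, the $I$-function is the $J$-function evaluated at the mirror map. Every nonzero quasimap degree satisfies $\theta(\beta)>0$, so the mirror map is $g_1t$ times the unit class, and the string equation gives the factor $e^{-g_1t}$.

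\section{Slant sums with flag quivers}\label{sec:pot}

\subsection{Review of Whittaker functions}

For $GL_k$, Givental's integral \cite{GivFlag} is
\[
\psi_a(y)=\int\exp\Big(\sum_{j=1}^ka_j\big(|x^j|-|x^{j-1}|\big)-\sum_{1\leq i\leq j<k}\big(e^{x^j_i-x^{j+1}_i}+e^{x^{j+1}_{i+1}-x^j_i}\big)\Big)dx .
\]
Here $x^j\in\R^j$, $|x^j|$ is the sum of its coordinates, $x^k=y$, and we integrate over $x^1,\dots,x^{k-1}$. For $G$ we take the product over the vertices, with $a\in\ft_\C$ and $y\in\ft^*$. Put
\[
\mathsf H=\Delta-2\sum_{\alpha\text{ simple}}e^{-(\alpha,y)},\qquad s(a)=\prod_\alpha\frac1{\Gamma(\alpha(a))}=\prod_{\alpha>0}\frac{-\alpha(a)\sin\pi\alpha(a)}{\pi}.
\]
We use the following standard facts, see \cite{GivFlag,KL} and \cite[\S2]{OSZ}.
\begin{itemize}
\item The function $\psi_a(y)$ is entire and Weyl invariant in $a$, and $\mathsf H\psi_a=(a,a)\psi_a$.
\item For $\xi\in\fz$ we have $\psi_a(y+\xi)=e^{\xi(a)}\psi_a(y)$ and $\psi_{a+\xi}(y)=e^{(\xi,y)}\psi_a(y)$.
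\item Up to a constant factor, $\varphi\mapsto\int\varphi(y)\psi_{-a}(y)\,dy$ is an isometry of $L^2(\ft^*)$ onto the Weyl invariant functions in $L^2(i\ft,s(a)\,da)$.
\end{itemize}

We will also use Laplace's method in the following form. Let $\mathcal F$ be a finite sum of exponentials of linear forms on a real vector space, and assume that $\mathcal F$ is proper. Then $\mathcal F$ is strictly convex, with a unique minimum $v_*$. As $L\to\infty$, the average of a continuous function of at most exponential growth, against the probability measure proportional to $\exp(-e^L\mathcal F)\,dv$, tends to its value at $v_*$.

For $L\in\R$, set
\[
y_L=-L\sum_{\alpha>0}\alpha,\qquad h_L(a)=\frac{\psi_a(y_L)\,\psi_{-a}(y_L)}{\psi_0(y_L)^2}.
\]
Thus $(\alpha,y_L)=-2L$ for each simple root $\alpha$.

\begin{lemma}\label{lem:whit}
\begin{enumerate}
\item Let $c\in\ft$ be strictly dominant. Then $e^{-(c,y)}\psi_c$ and $e^{-(c,y)}\nabla\psi_c$ are bounded. The first of these tends to $\prod_{\alpha>0}\Gamma(\alpha(c))$ when $(\alpha,y)\to\infty$ for all simple $\alpha$.
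\item For each $\epsilon>0$, we have $|\psi_a(y)|\leq Ce^{\epsilon|y|}$ whenever $\re a$ is small enough.
\item For $0<\phi<\pi/2$, we have $|\psi_a(y)|\leq C\exp\big(-\phi\sum_{\alpha>0}|\im\alpha(a)|\big)$, locally uniformly in $y$ and $\re a$.
\item As $L\to\infty$, $h_L\to1$ locally uniformly on $\ft_\C$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to consider $GL_k$.

For (1), omit the terms $e^{x^{j+1}_{i+1}-x^j_i}$ and use the variables $x^{j+1}_i-x^j_i$. The integral becomes $e^{(c,y)}\prod_{i<j}\Gamma(c_i-c_j)$. This gives the bound, and dominated convergence gives the limit. The gradient is treated in the same way, using $ue^{-u}\leq e^{-u/2}$ for $u\geq 0$.

For (2), note that $|\psi_a|\leq\psi_{\re a}$, and that $\psi_c$ is convex and symmetric in real $c$. Up to a small central shift, $\re a$ lies in the convex hull of the Weyl orbit of a small strictly dominant $c$, and we apply (1).

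For (3), we may assume that $\im a$ is dominant. Shift every coordinate of $x^j$ by $i\phi(k-j)$. Each exponential term is multiplied by $e^{\pm i\phi}$, so the integral still converges. The linear term contributes the stated factor.

For (4), substitute $x^j_i\mapsto x^j_i-L(j+1-2i)$. This preserves the sums $|x^j|$, replaces the top row by $0$, and multiplies each exponential term by $e^L$. By Laplace's method, $\psi_a(y_L)/\psi_0(y_L)\to e^{\mu(a)}$ locally uniformly, for some linear form $\mu$. The limits for $a$ and $-a$ cancel.
\end{proof}

\subsection{The potential}

Order the arrows of $Q$. For an arrow $i\to j$, list the weights of $\C^{r_j}$ and of $(\C^{r_i})^*$, each from highest to lowest. The coordinates $w_\rho$ of this arrow then form a matrix $(w_{ab})$, where $w_{ab}$ belongs to the sum of the $a$th weight of the first list and the $b$th weight of the second.

Let $\alpha$ be a simple root at a vertex. For each arrow into the vertex, $\alpha$ is the difference of the weights of two consecutive rows $a,a+1$, and we list the pairs $(w_{ab},w_{a+1,b})$ with $b$ increasing. For each arrow out of the vertex, $\alpha$ singles out two consecutive columns $b,b+1$, and we list the pairs $(w_{ab},w_{a,b+1})$ with $a$ increasing. Concatenate these lists in the order of the arrows, and call the result $(u_1,v_1),(u_2,v_2),\dots$. Then
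\[
(\alpha,\wt(w))=\sum_j(u_j-v_j).
\]
Define integral linear forms on $\R^N$ by
\begin{equation}\label{eq:forms}
\sigma_\rho=w_\rho,\qquad \sigma_{\alpha,j}=\sum_{l<j}(u_l-v_l)-v_j .
\end{equation}
Let $E$ be the set of all the indices $\rho$ and $(\alpha,j)$.

\begin{definition}
Put $\pot_0=\sum_\rho e^{-w_\rho}$ and $\varepsilon_\alpha=\sum_je^{-\sigma_{\alpha,j}}$. The \emph{slant sum potential} and its \emph{kernel} are
\[
\pot(w;y)=\pot_0(w)+\sum_{\alpha\text{ simple}}e^{-(\alpha,y)}\varepsilon_\alpha(w),\qquad K(y,z)=\int_{\wt(w)=z-y}e^{-\pot(w;y)}\,dw .
\]
We write $(\cK\varphi)(y)=\int K(y,z)\varphi(z)\,dz=\int_{\R^N}e^{-\pot(w;y)}\varphi(y+\wt(w))\,dw$.
\end{definition}

Since $\rho(a_0)>0$ for all $\rho$, the function $\pot_0$ grows exponentially on the preimage under $\wt$ of a compact set. In particular $K$ is finite and continuous. For $a$ with $\re\rho(a)>0$ for all $\rho$, we have
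\begin{equation}\label{eq:F}
F(a):=\prod_\rho\Gamma(\rho(a))=\int_{\R^N}e^{-\pot_0(w)-(a,\wt(w))}\,dw .
\end{equation}

Let $D_{\alpha,j}=\partial/\partial u_j-\partial/\partial v_j$, so that $D_{\alpha,j}\wt=\alpha$.

\begin{lemma}\label{lem:skew}
For all $(\alpha,j)$ and $(\alpha',l)$ we have $D_{\alpha,j}\sigma_{\alpha',l}+D_{\alpha',l}\sigma_{\alpha,j}=(\alpha,\alpha')$.
\end{lemma}

\begin{proof}
Suppose first that $\alpha$ and $\alpha'$ belong to the same vertex. Their pairs are then indexed by the same ordered set of rows and columns. If $j<l$, the two terms are $(\alpha,\alpha')$ and $0$, and the case $j>l$ is symmetric. If $j=l$, both terms are $1$ when $\alpha=\alpha'$. They are $0$ and $-1$ in some order when the roots are adjacent, and both vanish otherwise.

Now suppose that the vertices differ, so $(\alpha,\alpha')=0$. If the two pairs lie in different matrices, then $\sigma_{\alpha',l}$ depends on the matrix of the first pair at most through the pairing of $\alpha'$ with its total weight. So the first term vanishes, and likewise the second.

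Finally, let the pairs lie in one matrix. Say that $\alpha$ acts on rows $a,a+1$ and $\alpha'$ on columns $b,b+1$. We label the first pair by its column $j$ and the second by its row $l$. Up to variables from other matrices,
\[
\sigma_{\alpha,j}=\sum_{c<j}w_{ac}-\sum_{c\leq j}w_{a+1,c}.
\]
Hence $D_{\alpha',l}\sigma_{\alpha,j}$ equals $1$ for $(l,j)=(a,b+1)$, equals $-1$ for $(l,j)=(a+1,b)$, and vanishes otherwise. Transposing, we find the opposite values for $D_{\alpha,j}\sigma_{\alpha',l}$.
\end{proof}

\begin{lemma}\label{lem:toda}
For $\varphi\in C_c^\infty(\ft^*)$ we have $\mathsf H\cK\varphi=\cK\mathsf H\varphi$.
\end{lemma}

\begin{proof}
Consider the vector fields $\mathsf e_\alpha=\sum_je^{-\sigma_{\alpha,j}}D_{\alpha,j}$. They satisfy
\begin{gather*}
\mathsf e_\alpha\wt=\varepsilon_\alpha\,\alpha,\qquad \operatorname{div}\mathsf e_\alpha=-\varepsilon_\alpha,\qquad \mathsf e_\alpha\pot_0=1-e^{-(\alpha,\wt)},\\
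\mathsf e_\alpha\varepsilon_{\alpha'}+\mathsf e_{\alpha'}\varepsilon_\alpha=-(\alpha,\alpha')\,\varepsilon_\alpha\varepsilon_{\alpha'}.
\end{gather*}
The third identity is the telescoping sum $\sum_je^{-\sigma_{\alpha,j}}(e^{-v_j}-e^{-u_j})$, and the fourth follows from Lemma \ref{lem:skew}.

Write $q_\alpha=e^{-(\alpha,y)}$, and regard $\varphi=\varphi(y+\wt(w))$ as a function of $w$. Differentiation under the integral sign shows that $\mathsf H\cK\varphi-\cK\mathsf H\varphi$ is the integral of $e^{-\pot}$ times
\[
2\sum_\alpha q_\alpha\,\mathsf e_\alpha\varphi+\Big(\sum_{\alpha,\alpha'}q_\alpha q_{\alpha'}(\alpha,\alpha')\varepsilon_\alpha\varepsilon_{\alpha'}-2\sum_\alpha q_\alpha\big(\varepsilon_\alpha+1-e^{-(\alpha,\wt)}\big)\Big)\varphi .
\]
The integrand decays doubly exponentially, so we may integrate by parts. This replaces $\mathsf e_\alpha\varphi$ by
\[
(\mathsf e_\alpha\pot-\operatorname{div}\mathsf e_\alpha)\,\varphi=\Big(1-e^{-(\alpha,\wt)}+\sum_{\alpha'}q_{\alpha'}\,\mathsf e_\alpha\varepsilon_{\alpha'}+\varepsilon_\alpha\Big)\varphi .
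\]
The terms linear in the $q_\alpha$ cancel. The quadratic terms cancel by the fourth identity.
\end{proof}

\subsection{The partition function of the slant sum}

\begin{proposition}\label{prop:eigen}
If $\re a$ is close to $a_0$, then $\cK\psi_{-a}=F(a)\psi_{-a}$.
\end{proposition}

\begin{proof}
By \eqref{eq:F} and Lemma \ref{lem:whit}(2), both sides are holomorphic in $a$. So we may assume that $c=-a$ is real and strictly dominant.

Apply Lemma \ref{lem:toda} to $\varphi=\vartheta(\,\cdot\,/R)\,\psi_c$, where $\vartheta$ is a cutoff function equal to $1$ near $0$. By Lemma \ref{lem:whit}(1) and \eqref{eq:F}, we can let $R\to\infty$ by dominated convergence. We obtain $\mathsf H\cK\psi_c=(c,c)\cK\psi_c$ in the sense of distributions, and $\cK\psi_c$ is smooth by elliptic regularity. Hence
\[
g(y)=e^{-(c,y)}\big(\cK\psi_c-F(a)\psi_c\big)(y)
\]
satisfies $\tfrac12\Delta g+(c,\nabla g)=\sum_\alpha q_\alpha\, g$. The same lemma and formula show that $g$ is bounded, and that $g\to0$ when $(\alpha,y)\to\infty$ for all simple $\alpha$.

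We finish with the uniqueness argument of \cite{BO}. Let $Y_t$ be a Brownian motion with drift $c$, started at $y$. Then $g(Y_t)\exp\big(-\int_0^t\sum_\alpha q_\alpha(Y_u)\,du\big)$ is a bounded martingale. It tends to $0$ almost surely, since $(\alpha,Y_t)\to\infty$ for each simple $\alpha$. Thus $g(y)=0$.
\end{proof}

\begin{theorem}\label{thm:slant}
There is a nonzero constant $\kappa$ such that, for all $y,z\in\ft^*$,
\[
K(y,z)=\kappa\int_{a_0+i\ft}F(a)\,s(a)\,\psi_{-a}(y)\,\psi_a(z)\,da .
\]
\end{theorem}

\begin{proof}
Replacing $\pot$ by $\pot_0$ increases $K$, and by \eqref{eq:F} the resulting function of $z-y$ has Laplace transform $F$. Since $F$ is holomorphic and exponentially decreasing in a tube around $a_0+i\ft$, the function $z\mapsto e^{-(a_0,z)}K(y,z)$ decays exponentially. Proposition \ref{prop:eigen} computes its Whittaker transform, and the asserted formula is the inverse transform.

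By Lemma \ref{lem:whit}(3), the product $s(a)\psi_{-a}(y)\psi_a(z)$ is $O(e^{\epsilon|\im a|})$ for every $\epsilon>0$. So the integral converges absolutely and locally uniformly in $z$. Both sides are continuous, and hence they agree everywhere.
\end{proof}

\section{The branching rule}\label{sec:branch}

\subsection{A toric residue expansion}

We keep a generic character $\chi\in\fc$ fixed.

\begin{lemma}\label{lem:MB}
Let $H$ be an entire function on $\ft_\C$ which is $O(e^{\epsilon|\im a|})$ for every $\epsilon>0$, locally uniformly in $\re a$. As $\tau\to+\infty$, there is an asymptotic expansion
\[
\int_{a_0+i\ft}F(a)H(a)e^{\tau\chi(a)}\frac{da}{(2\pi i)^{\ell}}\sim\sum_{d\text{ effective}}e^{-\tau\chi(d)}\int_{X_T}e^{\tau\chi(x)}H(x-d)\prod_\rho\rho(x)\,\Gamma(\rho(x-d)).
\]
\end{lemma}

\begin{proof}
For $m\in\Z_{\geq0}^N$, let $B_m(\eta)$ be the integral of $e^{-\sum m_\rho w_\rho}$ over $\{w\geq0:\wt(w)=\eta\}$. It has at most polynomial growth in $\eta$. When $\eta$ lies in the chamber of $\chi$ for $T$, the domain is a moment polytope of $X_T$. The Duistermaat--Heckman localization formula \cite{AB}, for the one-parameter subgroup $m$, gives
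\begin{equation}\label{eq:DH}
B_m(\eta)=\sum_de^{-\eta(d)}\int_{X_T}e^{\eta(x)}\prod_\rho\frac{\rho(x)}{\rho(x-d)+m_\rho}.
\end{equation}
Indeed, the fixed components correspond to the cocharacters $d$ for which $\{\rho:\rho(d)=m_\rho\}$ is the support of a stable point. Such a component is cut out by the remaining coordinates, and its normal weights are $\rho(x-d)+m_\rho$. These $d$ are effective and finite in number. Every other $d$ contributes zero.

Fix $k\geq0$ and a large integer $M$. Put $\Phi(a)=H(a)\prod_\rho\Gamma(\rho(a)+M)$ and
\[
\hat\Phi(\eta)=\int_{i\ft}\Phi(a)e^{\eta(a)}\frac{da}{(2\pi i)^\ell}.
\]
The function $\Phi$ is holomorphic and exponentially decreasing for $|\re a|\leq c_1M$, where $c_1>0$ depends only on $\mathbf N$. Moving the contour gives $\hat\Phi(\eta)=O(e^{-c_1M|\eta|})$.

Expand each factor $\Gamma(\rho)/\Gamma(\rho+M)$ in partial fractions. Our integral becomes a finite linear combination of the integrals
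\[
\int_{a_0+i\ft}\frac{\Phi(a)\,e^{\tau\chi(a)}}{\prod_\rho(\rho(a)+m_\rho)}\frac{da}{(2\pi i)^\ell}=\int_{\ft^*}B_m(\tau\chi-\eta)\,\hat\Phi(\eta)\,d\eta .
\]
We claim that $B_m$ may be replaced here by the terms of \eqref{eq:DH} with $\chi(d)\leq k$, at the cost of an error $O(e^{-(k+1/3)\tau})$. For small $\delta>0$ depending on $k$, formula \eqref{eq:DH} applies on the ball $|\eta|\leq\delta\tau$. By \eqref{eq:eff}, the discarded terms have the claimed size on this ball. Outside the ball, $B_m$ and the retained terms are $O(e^{C|\eta|})$ with $C$ independent of $M$. Their contribution is within the error once $M$ is large.

By Fourier inversion, integrating a retained term against $\hat\Phi$ inserts the factor $\Phi(x-d)$. Recombining the partial fractions gives the lemma.
\end{proof}

\subsection{Branching for the slant sum}

Let $\widehat\Gamma_X=\prod_\rho\Gamma(1+\rho(x))/\prod_\alpha\Gamma(1+\alpha(x))$ be the Gamma class of $X$.

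\begin{theorem}\label{thm:branch}
Fix $L\in\R$ and $\xi\in\fz$. As $\tau\to+\infty$,
\[
K(y_L,\,y_L+\tau\chi+\xi)\sim\kappa_L\sum_\beta(-1)^{\theta(\beta)}e^{-(\tau\chi+\xi)(\beta)}\int_Xe^{\tau\chi+\xi}\;\widehat\Gamma_X\;I_\beta^{h_L}(-x),
\]
where $\kappa_L\neq0$ does not depend on $\xi$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:slant}, the left-hand side is a nonzero multiple of the integral in Lemma \ref{lem:MB} for $H(a)=s(a)h_L(a)e^{\xi(a)}$. The growth condition holds by Lemma \ref{lem:whit}(3). We have
\begin{align*}
\rho(x)\,\Gamma(\rho(x-d))&=(-1)^{\rho(d)}\,\Gamma(1+\rho(x))\,\frac{\Gamma(1+\rho(-x))}{\Gamma(1+\rho(-x+d))},\\
s(x-d)&=s(x)\prod_{\alpha>0}(-1)^{\alpha(d)}\frac{\alpha(-x+d)}{\alpha(-x)},
\end{align*}
and $h_L$ is even. Summing over the $d$ with $d|_\fz=\beta$ produces $I^{h_L}_\beta(-x)$. Finally $s(x)=\prod_\alpha\alpha(x)/\Gamma(1+\alpha(x))$, so \eqref{eq:martin} applies.
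\end{proof}

Each summand is $e^{-\tau\chi(\beta)}$ times a polynomial in $\tau$ of degree at most $n$. The coefficient of $\tau^n$ is
\begin{equation}\label{eq:top}
\kappa_L\,\Big(\int_X\frac{\chi^n}{n!}\Big)\,(-1)^{\theta(\beta)}e^{-\xi(\beta)}\,I_\beta^{h_L}(0).
\end{equation}
Here $\int_X\chi^n>0$, and $I_0^{h_L}=h_L$ takes the value $1$ at the origin.

\section{From branching to mirrors}\label{sec:mirror}

\subsection{The Laurent polynomial}

Consider the rational polyhedral cone and its slices
\[
\mathcal C=\{w\in\R^N:\ \wt(w)\in\fz,\ \sigma_e(w)\geq0\text{ for all }e\in E\},\qquad P_\chi=\mathcal C\cap\wt^{-1}(\chi).
\]
The slices are bounded, because $w\geq0$ on $\mathcal C$. We call $e\in E$ \emph{frozen} if $\sigma_e$ vanishes on $\mathcal C$, and we let $S$ be the set of frozen indices. Put
\[
U=\operatorname{span}\mathcal C,\qquad V=\ker\wt,\qquad V_0=U\cap V,
\]
and choose a rational complement $V_1$ to $V_0$ in $V$. The function
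\[
\pot_S=\sum_{e\in S}e^{-\sigma_e}
\]
descends to $V/V_0\cong V_1$. It is proper there. Indeed, suppose that $v\in V$ has $\sigma_e(v)\geq0$ for all $e\in S$. Adding a small multiple of $v$ to a relative interior point of $\mathcal C$ gives a point of $\mathcal C$, so $v\in V_0$.

Let $v_*\in V_1$ be the minimum of $\pot_S$, and set $c_e=e^{-\sigma_e(v_*)}$. In exponential coordinates, $v_*$ is a nondegenerate critical point of a Laurent polynomial over $\mathbb Q$. So the positive numbers $c_e$ are algebraic. We write $\mathsf x^{\sigma_e}$ for the Laurent monomial whose exponent is the restriction of $\sigma_e$ to the lattice $V_0\cap\Z^N$.

\begin{theorem}\label{thm:main}
We have $\dim V_0=n$, and there is a unique $p\in P_\theta$ such that $\sigma_e(p)\geq1$ for all $e\notin S$. Let $E_1=\{e\in E:\sigma_e(p)=1\}$ and
\[
\tilde f=\sum_{e\in E_1}c_e\,\mathsf x^{\sigma_e},\qquad f=\tilde f-\CT(\tilde f).
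\]
Then $f$ is a mirror of $X$. Its Newton polytope is polar to the $n$-dimensional polytope $P_\theta-p$.
\end{theorem}

The proof occupies the rest of this section. For a vector $\nu$ of nonnegative integers indexed by a subset of $E$, we write $\sigma_\nu=\sum\nu_e\sigma_e$, $|\nu|=\sum\nu_e$, and $\nu!=\prod\nu_e!$.

\subsection{Leading poles of exponential integrals}

Let $\chi$ be a nonzero character and let $b_e>0$ for $e\in E$. Consider
\[
J(\tau)=\int_{\wt(w)=\tau\chi}\exp\Big(-\sum_{e\in E}b_ee^{-\sigma_e(w)}\Big)dw,\qquad \hat J(\zeta)=\int_0^\infty e^{-\zeta\tau}J(\tau)\,d\tau .
\]
If $P_\chi$ is nonempty, let $m$ be its dimension, let $V_\chi\subset V$ be the subspace parallel to it, and let $S_\chi$ be the set of $e$ such that $\sigma_e$ vanishes on it.

\begin{lemma}\label{lem:pole}
The function $\hat J$ extends meromorphically to $\C$. It is entire if $P_\chi$ is empty. Otherwise its poles have order at most $m+1$, and the coefficient of $(\zeta+k)^{-m-1}$ at $\zeta=-k$ is
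\[
m!\,\vol(P_\chi)\sum_\nu\frac{(-1)^{|\nu|}\,b^\nu}{\nu!}\int_{V/V_\chi}\exp\Big(-\sigma_\nu(v)-\sum_{e\in S_\chi}b_ee^{-\sigma_e(v)}\Big)dv .
\]
The sum is over the finitely many $\nu\in\Z_{\geq0}^{E\setminus S_\chi}$ such that $\sigma_\nu=k$ identically on $P_\chi$.
\end{lemma}

\begin{proof}
Regard $\tau$ as a linear form on $\wt^{-1}(\R\chi)$, so that $\hat J$ is an integral over the half-space $\tau\geq0$. Subdivide this half-space by a rational simplicial fan such that no $\sigma_e$ changes sign on any cone. The cone $\mathcal C_\chi$ over $P_\chi$ is a union of cones of this fan, and $\tau>0$ on $\mathcal C_\chi\setminus\{0\}$.

Take a maximal cone with integral generators $\gamma_j$, and write $w=-\sum_j\gamma_j\log t_j$. Up to the factor $|\det(\gamma_j)|$, this cone contributes
\[
\int_{[0,1]^{\dim V+1}}\varphi(t)\prod_jt_j^{\zeta\tau(\gamma_j)-1}\,dt,\qquad \varphi(t)=\exp\Big(-\sum_eb_e\prod_jt_j^{\sigma_e(\gamma_j)}\Big).
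\]
In each monomial the exponents are all nonnegative or all nonpositive. So $\varphi$ is smooth on the closed cube, and it vanishes to infinite order along $t_j=0$ unless $\gamma_j\in\mathcal C_\chi$. Taylor expansion in the variables $t_j$ with $\gamma_j\in\mathcal C_\chi$ gives the continuation. The order of a pole is at most the number of these variables, which is at most $m+1$.

Suppose that $\gamma_0,\dots,\gamma_m\in\mathcal C_\chi$. Then $\sigma_e$ vanishes on these generators for $e\in S_\chi$, and it is positive on at least one of them for $e\notin S_\chi$. The pole of order $m+1$ at $-k$ comes from the Taylor coefficient of $\prod_{j\leq m}t_j^{k\tau(\gamma_j)}$, divided by $\prod_{j\leq m}\tau(\gamma_j)$. This coefficient is the sum over $\nu$ in the statement. It is integrated over the image of the remaining generators' cone in $\wt^{-1}(\R\chi)/\operatorname{span}\mathcal C_\chi=V/V_\chi$.

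For fixed $\gamma_0,\dots,\gamma_m$, these images tile $V/V_\chi$. It remains to sum $|\det(\gamma_0,\dots,\gamma_m)|/\prod_{j\leq m}\tau(\gamma_j)$ over the $(m+1)$-dimensional cones in $\mathcal C_\chi$, and this sum is $m!\vol(P_\chi)$.
\end{proof}

\subsection{Factorization and the quantum period}

Let $\chi\in\fc$ be generic. The function $K(y_L,y_L+\tau\chi)$ has the form $J(\tau)$. By Theorem \ref{thm:branch} and \eqref{eq:top}, its Laplace transform has a pole of order exactly $n+1$ at $0$. In Lemma \ref{lem:pole} only $\nu=0$ contributes at $k=0$, so the order is also exactly $m+1$. Hence $P_\chi$ is nonempty and has dimension $n$.

The closed cone $\wt(\mathcal C)$ therefore contains the open cone $\fc$. So for every $\chi\in\fc$, including $\chi=\theta$, the slice $P_\chi$ meets the relative interior of $\mathcal C$. It follows that $S_\chi=S$, $V_\chi=V_0$, and $\dim V_0=n$.

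Call $\nu\in\Z_{\geq0}^{E\setminus S}$ a \emph{relation} if $\sigma_\nu$ vanishes on $V_0$. Its \emph{degree} is the linear functional $\beta(\nu)$ on $\fz$ such that $\sigma_\nu=\beta(\nu)\circ\wt$ on $U$. There are finitely many relations of each degree. Let $\mathbb E_L$ denote the average over $V_1$ against the probability measure proportional to $\exp(-e^L\pot_S)$.

\begin{proposition}\label{prop:compare}
For every $\beta$ and $L$,
\[
\sum_{\beta(\nu)=\beta}\frac{(-1)^{|\nu|}}{\nu!}\,e^{L(|\nu|-\theta(\beta))}\,\mathbb E_L\big[e^{-\sigma_\nu}\big]=(-1)^{\theta(\beta)}I_\beta^{h_L}(0).
\]
\end{proposition}

\begin{proof}
We have $\sigma_\rho(\one)=1$ and $\sigma_{\alpha,j}(\one)=-1$. Therefore
\[
\pot(w;y_L)=\sum_{e\in E}\exp\big(L-L\sigma_e(\one)-\sigma_e(w)\big).
\]
Choose any $p\in P_\theta$ and any $w_\xi\in U$ with $\wt(w_\xi)=\xi$. Translate $w$ by $w_\xi+L(p-\one)$, which has weight $\xi$. This shows that $K(y_L,y_L+\tau\chi+\xi)=J(\tau)$ with
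\begin{equation}\label{eq:b}
b_e=\exp\big(L-L\sigma_e(p)-\sigma_e(w_\xi)\big).
\end{equation}
For frozen $e$ we get $b_e=e^L$. For a relation of degree $\beta$ we get $b^\nu=e^{L(|\nu|-\theta(\beta))}e^{-\xi(\beta)}$.

We now compute the coefficient of $(\zeta+k)^{-n-1}$ in $\hat J$ by Lemma \ref{lem:pole} and by \eqref{eq:top}, and divide by the coefficient for $k=0$. The two answers are finite sums over the $\beta$ with $\chi(\beta)=k$. Their summands are $e^{-\xi(\beta)}$ times the two sides of the proposition. Since $\xi$ is arbitrary, they agree term by term.
\end{proof}

Let $L\to\infty$ in Proposition \ref{prop:compare}. By Lemma \ref{lem:whit}(4), the right-hand side tends to $(-1)^{\theta(\beta)}g_\beta$. By Laplace's method, $\mathbb E_L[e^{-\sigma_\nu}]\to c^\nu>0$. On the left, the terms with the largest value of $|\nu|$ have the same sign and cannot cancel. As the limit is finite, we conclude that
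\begin{equation}\label{eq:ineq}
|\nu|\leq\theta(\beta(\nu))\qquad\text{for every relation $\nu$.}
\end{equation}

Apply Farkas' lemma to the rational inequalities $\sigma_e\geq1$, $e\notin S$, on the affine space $U\cap\wt^{-1}(\theta)$. A certificate of infeasibility could be scaled to a relation that violates \eqref{eq:ineq}. So the inequalities have a solution $p$, which we now fix. It lies in $P_\theta$.

Since $\theta(\beta(\nu))=\sigma_\nu(p)$, equality holds in \eqref{eq:ineq} exactly when $\nu$ is supported on $E_1$. The limit of Proposition \ref{prop:compare} is therefore
\begin{equation}\label{eq:gbeta}
g_\beta=\sum_{\substack{\nu\in\Z_{\geq0}^{E_1}\text{ a relation}\\ \beta(\nu)=\beta}}\frac{c^\nu}{\nu!}.
\end{equation}
Summing over $\theta(\beta)=k$ gives $g_k=\CT(\tilde f^k)/k!$. In particular $g_1=\CT(\tilde f)$, and Theorem \ref{thm:I} gives
\[
\sum_k\CT(f^k)\frac{t^k}{k!}=e^{-g_1t}\sum_kg_kt^k=G_X(t).
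\]

\subsection{The Newton polytope}

It remains to identify the Newton polytope and to show that $p$ is unique. For this we use the second coefficient in the branching rule.

\begin{lemma}\label{lem:facet}
For generic $\chi\in\fc$, every facet of $P_\chi$ is the zero set in $P_\chi$ of some $\sigma_e$ with $e\in E_1$.
\end{lemma}

\begin{proof}
Let $Z_L=\int_{V_1}\exp(-e^L\pot_S)$. By Theorem \ref{thm:branch} and Lemma \ref{lem:pole}, for fixed $L$ we have
\begin{equation}\label{eq:second}
K(y_L,y_L+\tau\chi)/Z_L=\vol(P_\chi)\,\tau^n+B(L)\,\tau^{n-1}+o(\tau^{n-1}).
\end{equation}
The ratio $B(L)/\vol(P_\chi)$ is the ratio of the top two coefficients of $\int_Xe^{\tau\chi}\,\widehat\Gamma_X\,h_L(x)$. So $B(L)$ stays bounded as $L\to\infty$, by Lemma \ref{lem:whit}(4).

Choose a relative interior point $p'$ of $P_\chi$. For $e\notin S$ and $0\leq\delta\leq1$, put
\[
m_e(\delta)=\sigma_e(p')+\delta(\sigma_e(p)-1),\qquad \Pi_\delta=\{v\in V_0:\sigma_e(v)+m_e(\delta)\geq0\text{ for all }e\notin S\}.
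\]
Then $\Pi_\delta\supset\Pi_0=P_\chi-p'$. Suppose that the lemma fails for some facet. Every inequality that defines this facet is strictly relaxed as $\delta$ increases. Hence $\vol(\Pi_\delta)\geq\vol(P_\chi)+c_2\delta$ for some $c_2>0$ and all small $\delta$.

Take $L>0$ and $\delta=L/\tau$. Use \eqref{eq:b} with $w_\xi=0$, and write $w=\tau p'+v_0+v_1$ with $v_i\in V_i$. The left-hand side of \eqref{eq:second} becomes $\mathbb E_L[R]$, where
\[
R(v_1)=\int_{V_0}\exp\Big(-\sum_{e\notin S}e^{-\tau m_e(\delta)-\sigma_e(v_0)-\sigma_e(v_1)}\Big)dv_0 .
\]
In the following, the constants $C_i$ do not depend on $\tau$, $L$ or $v_1$. Choose $C_1$ with $|\sigma_e(v_1)|\leq C_1\sigma_e(p')|v_1|$ for all $e\notin S$, and let $\lambda=\tau-C_1|v_1|$. If $\lambda>0$, then $e^{-u}\geq1-u$ gives
\[
R(v_1)\geq\int_{\lambda\Pi_\delta}\Big(1-\sum_{e\notin S}e^{-\lambda m_e(\delta)-\sigma_e(v_0)}\Big)dv_0\geq\lambda^n\vol(\Pi_\delta)-C_2(1+\lambda)^{n-1}.
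\]
Since also $R\geq0$, we find for all $v_1$ and all $\tau\geq\max(1,L)$ that
\[
R(v_1)\geq\tau^n\vol(\Pi_\delta)-C_3(1+|v_1|)\,\tau^{n-1}.
\]
Comparison with \eqref{eq:second} yields $B(L)\geq c_2L-C_3(1+\mathbb E_L|v_1|)$. As $\mathbb E_L|v_1|$ stays bounded, this contradicts the boundedness of $B(L)$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
Let $\mathcal C'=\{w\in U:\sigma_e(w)\geq0\text{ for all }e\in E_1\}$. By Lemma \ref{lem:facet}, the cones $\mathcal C\subset\mathcal C'$ have the same slices over a dense subset of $\fc$. Suppose that $w\in\mathcal C'\setminus\mathcal C$ has weight $\theta$. For small $\epsilon>0$, a neighborhood of $w+\epsilon p$ in $U$ lies in $\mathcal C'\setminus\mathcal C$, and its image under $\wt$ is a neighborhood of $(1+\epsilon)\theta$. This is a contradiction. Therefore
\[
P_\theta-p=\{v\in V_0:\sigma_e(v)\geq-1\text{ for all }e\in E_1\}.
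\]
This polytope is bounded. So the convex hull of the exponents of $\tilde f$ is its polar and contains the origin in its interior. Removing the constant term does not change the convex hull.

If $p''$ is another point with the properties of $p$, then $\sigma_e(p''-p)\geq0$ for all $e\in E_1$. Boundedness forces $p''=p$.
\end{proof}

\section{Consequences}\label{sec:cons}

\subsection{Quiver flag varieties}

Let $Q$ be acyclic with a unique source $0$, and let $r_0=1$. Let $\mathbf N^\circ\subset\mathbf N$ be the locus where, at each vertex $i\neq0$, the sum of the incoming maps is surjective. The associated \emph{quiver flag variety} is the smooth projective variety $X=\mathbf N^\circ/G$, see \cite{Craw}. It is a tower of Grassmann bundles. In the language of \cite{DKL}, each step of the tower glues earlier gauge vertices to the framing of a Grassmannian.

\begin{corollary}\label{cor:flag}
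Every Fano quiver flag variety of positive dimension has a mirror as in Theorem \ref{thm:main}.
\end{corollary}

\begin{proof}
Let $s_i=\sum_{j\to i}r_j$. If $s_i=r_i$, we delete the vertex $i$ and replace each path of length two through it by an arrow. This does not change $X$. So we may assume that $s_i>r_i$ for all $i\neq0$. The complement of $\mathbf N^\circ$ then has codimension at least two, and sections of the line bundle on $X$ attached to a character are semi-invariants on $\mathbf N$.

The line bundle of $\theta$ is $-K_X$, which is ample. So are the line bundles of all rational characters near $\theta$. Thus every point of $\mathbf N^\circ$ is semistable for all these characters. Since $r$ is indivisible, King's criterion shows that it is $\theta$-stable.

It follows that $X$ is an open subset of the irreducible variety $\mathbf N/\!\!/_\theta G$. As $X$ is projective, the two are equal, and every $\theta$-semistable point is stable. Hence Assumption \ref{ass} holds.
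\end{proof}

For the Kronecker quiver, every proper subdimension vector pairs nontrivially with $\theta$ when the two dimensions are coprime. So Theorem \ref{thm:main} also covers all coprime Kronecker moduli spaces of positive dimension.

\begin{corollary}
Under Assumption \ref{ass}, the invariants $\langle[\mathrm{pt}]\,\psi^{k-2}\rangle_{0,1,k}$ of $X$ are nonnegative.
\end{corollary}

\begin{proof}
They are the numbers $\CT(f^k)/k!$, and $f$ has positive coefficients.
\end{proof}

\subsection{Examples}

If all $r_i=1$, there are no roots. Then $S$ is empty, $p=\one$, and $\tilde f=\sum_\rho\mathsf x^{w_\rho}$ is Givental's toric mirror. The next example has nonabelian groups at both ends of its arrows.

\begin{example}
Let $Q$ have three arrows from a vertex of rank $2$ to a vertex of rank $3$. Then $X$ is the Fano sixfold considered in \cite{HK}. A point $w$ is a triple $(A,B,C)$ of $3\times2$ matrices. The condition $\wt(w)=\theta$ says that $A+B+C$ has row sums $6$ and column sums $9$.

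There are $39$ forms $\sigma_e$. Those attached to $A$ include
\[
\pm A_{12},\qquad \pm A_{21},\qquad \pm A_{31},\qquad A_{32},\qquad A_{21}-A_{31}-A_{32}.
\]
These eight forms are frozen. When $\wt(w)\in\fz$, the system \eqref{eq:forms} is invariant under exchanging $A$ with $C$ and rotating all three matrices by a half turn. This gives eight more frozen forms. At the point
\[
p=\left(\begin{pmatrix}4&0\\0&2\\0&0\end{pmatrix},\ \begin{pmatrix}1&1\\1&1\\1&1\end{pmatrix},\ \begin{pmatrix}0&0\\2&0\\0&4\end{pmatrix}\right)
\]
the other $23$ forms are at least $1$. The set $E_1$ consists of the six entries of $B$ and the seven forms $\sigma_{\alpha,j}$ whose pair lies in $B$. The entries of $B$ are coordinates on $V_0$, and we take $V_1=V\cap\{B=0\}$.

The minimum of $\pot_S$ has $A_{12}=0$ and $A_{21}=-A_{31}=A_{32}=\frac12\log2$, with the corresponding values for $C$. At this point $A$ and $C$ both have weight zero, so $c_e=1$ for all $e\in E_1$. We obtain
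\begin{multline*}
f=\sum_{a,b}x_{ab}+\frac1{x_{21}x_{31}}+\frac1{x_{12}x_{22}}+\frac1{x_{12}x_{31}}\\
+\frac{x_{22}}{x_{11}x_{21}x_{31}}+\frac{x_{22}}{x_{11}x_{12}x_{31}}+\frac{x_{21}}{x_{12}x_{22}x_{32}}+\frac{x_{21}}{x_{12}x_{31}x_{32}} .
\end{multline*}
The first nonzero constant terms of its powers are $\CT(f^3)=18$ and $\CT(f^6)=4590$.
\end{example}

\begin{remark}
In this example the critical point $v_*$ is irrational in exponential coordinates, but the coefficients of $f$ are integers. We expect that in general $f$ has integer coefficients after a rescaling of its variables. We have not proved this.
\end{remark}

\end{document}
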